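\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{C^{\mathrm{Bayes}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{The cost of Bayes-optimal linear classification\\ with imperfect training labels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider training labels that are corrupted with a probability depending, in an unknown way, on both the feature vector and the true class. When the Bayes decision boundary is linear and the feature distribution is arbitrary, the known polynomial-time methods need not approach the Bayes risk, while exhaustive search takes time exponential in the dimension $d$. We construct a classifier with excess risk at most $\epsilon$ for every distribution on $\{0,1\}^d$, every linear boundary and all Massart noise with a fixed bound below $1/2$. For $\epsilon\geq e^{-d}$, its sample size and running time are $\exp[O(\{d\log d\,\log(d/\epsilon)\}^{1/2})]$. We also prove that, for $e^{-d}\le\epsilon\leq d^{-1/4}/4$, no statistical query algorithm can improve this exponent by more than a factor of order $\log d$. Earlier lower bounds at polynomial accuracy were quasi-polynomial. The upper bound extends to Tsybakov's margin condition, and to continuous features under weak tail and anti-concentration conditions. The same method learns intersections of polynomially many halfspaces on $\{0,1\}^d$, with arbitrary weights and under any distribution, in time $\exp\{O(d^{1/2}\log d)\}$.
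\end{abstract}

\section{Introduction}

The labels in a training set are often wrong, and the errors are seldom spread evenly: an annotator may be reliable on one kind of case and careless on another. \citet{CFS} gave general conditions under which such feature- and class-dependent noise leaves the Bayes classifier unchanged. They deduced that nearest neighbour and kernel support vector machine classifiers remain consistent. They also showed that linear discriminant analysis is typically inconsistent, even under homogeneous noise. The robust methods in their study are thus nonparametric, and are subject to the curse of dimensionality. This leaves a basic question. If the Bayes boundary is a hyperplane and the noise does not move it, how hard is it to approach the Bayes risk in high dimensions?

For homogeneous noise \citep{AL}, polynomial time suffices under every feature distribution \citep{BFKV}. The standard heterogeneous model, due to \citet{Sloan} and now called \emph{Massart noise}, takes the true label to be the indicator of a halfspace and flips it with an unknown probability $\rho(x)\leq\rho<1/2$. Empirical risk minimization then needs only polynomially many observations \citep{MN}, so the difficulty is computational. Efficient and consistent methods are known for boundaries through the origin and well-behaved, for example isotropic log-concave, feature distributions \citep{ABHU,DKTZ}. \citet{DKKTZ} extended such results to the weaker margin condition of \citet{MT}.

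For arbitrary feature distributions, \citet{DGT} gave a polynomial-time classifier that predicts the noisy label with error at most $\rho+\epsilon$; see also \citet{CKMY}. This can be far from optimal, as Example~\ref{ex:rare} shows. Polynomial time is not enough to reach the optimum, either for statistical query algorithms \citep{CKMY,DK,NT} or, under a cryptographic assumption, in general \citep{DKMR}. However, when $1/\epsilon$ is polynomial in $d$, these lower bounds are only quasi-polynomial. In the other direction, we know of no published method that approaches the Bayes risk in time $e^{o(d)}$, even for binary features. In particular, the distribution-free analysis of polynomial regression \citep{KKMS} requires degree of order $d$ already for the majority function \citep{Paturi}.

Our first contribution is a result about unlabelled data. Suppose that an unknown halfspace contains a proportion $\epsilon$ of a set of points in $\{0,1\}^d$. Theorem~\ref{thm:pure} gives a randomized procedure that reweights the points so that all but a proportion $\delta$ of the weight lies inside the halfspace. Its success probability and the total weight it retains are both at least $e^{-K}$, where, up to logarithmic factors in $d$, $K$ is $[d\log\{1/(\epsilon\delta)\}]^{1/2}$. Nothing is assumed about the arrangement of the points, or about their distance from the boundary.

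Our second contribution is to use this result to settle the exponent in the question above, up to a logarithmic factor, for statistical query algorithms at polynomially small $\epsilon$. Theorem~\ref{thm:linear} gives a classifier that attains excess risk $\epsilon$ at a cost exponential in roughly $\{d\log(1/\epsilon)\}^{1/2}$. It covers Massart noise, and also the noise conditions of \citet{CFS} combined with a margin condition. Theorem~\ref{thm:lower} gives the corresponding lower bound, for every fixed $\rho>0$. The method also applies to intersections of halfspaces (Theorem~\ref{thm:poly}), where it gives a new bound even for perfect labels.

The closest earlier algorithms concern this last problem. \citet{APS} learn any function of $s$ halfspaces in $\mathbb{R}^d$ from perfect labels in time $\exp\{d^{1/2}(\log d)^{O(s)}\}$. They also look for a region on which a halfspace is nearly constant, but they do not control which side of the boundary it lies on. We need to reach a prescribed side, however rare it is and however close to the boundary its points lie. \citet{PV} learn intersections of $s$ halfspaces with geometric margin $\gamma$, with exponent of order $\{d\log(1/\gamma)\log s\}^{1/2}$. They sample from a convex body defined by many correctly labelled points and a few guessed ones, and the first step in the proof of our Proposition~\ref{prop:body} adapts their volume argument. Two further ideas are needed here. Since no label can be trusted, we define the body without labels, and obtain purity by translating it along the unknown normal vector. Since the margin of a halfspace on $\{0,1\}^d$ can be exponentially small \citep{Hastad}, we first create a margin, by a counting argument for sums of observations. For halfspaces with small integer weights, one-sided approximations with a square-root exponent were obtained by \citet{KT}, using polynomials.

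Section~\ref{sec:setting} sets out the model, and Section~\ref{sec:pure} presents the reweighting theorem. Section~\ref{sec:risk} contains the upper and lower bounds for classification, which are compared in Section~\ref{sec:comp}. All proofs are in the appendix.

We write $[n]=\{1,\ldots,n\}$ and $t_+=\max(t,0)$, and use $\|\cdot\|$ and $\|\cdot\|_\infty$ for the Euclidean and supremum norms. For a vector of weights $\nu\in[0,1]^n$ and $g\in\mathbb{R}^n$, let $\nu(g)=\sum_i\nu_ig_i$ and $\av{g}=n^{-1}\sum_ig_i$. Products of such vectors are taken entrywise, and $\nu(A)$ is the weight of a set $A$ of indices. Throughout, $D=d+1$ and $\bar x=(x^T,1)^T\in\mathbb{R}^D$ for $x\in\mathbb{R}^d$. The symbols $c_1,c_2,\ldots$ denote positive universal constants.

\begin{example}\label{ex:rare}
Suppose that class 1 is a halfspace of probability 0.05. Within each class, let the mislabelling probability vary between 0 and $\rho=0.1$, with mean 0.05. The classifier that always predicts class 0 disagrees with the noisy label with probability $2\times0.05\times0.95=0.095$. It therefore meets the guarantee $\rho+\epsilon$ for every $\epsilon>0$, although it never detects class 1. By contrast, Theorem~\ref{thm:linear} with $\epsilon=0.0005$ gives a classifier that detects at least 99\% of class 1, with a false positive rate below 0.1\%.
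\end{example}

\section{Statistical setting}\label{sec:setting}

We follow the notation of \citet{CFS}. Let $(X,Y,\tilde Y)$ take values in $\mathbb{R}^d\times\{0,1\}^2$, where $Y$ is the true label and $\tilde Y$ the recorded one. The training data are $n$ independent copies $(X_i,\tilde Y_i)$ of $(X,\tilde Y)$. Define
\[
\eta(x)=\PP(Y=1\mid X=x),\qquad \tilde\eta(x)=\PP(\tilde Y=1\mid X=x),
\]
and let $\CB=\one_{\{\eta\geq1/2\}}$ and $\tilde C^{\mathrm{Bayes}}=\one_{\{\tilde\eta\geq1/2\}}$. A classifier $C$ has risk $R(C)=\PP\{C(X)\neq Y\}$ and corrupted risk $\tilde R(C)=\PP\{C(X)\neq\tilde Y\}$. These probabilities average over the training data and any internal randomization. The excess risk $R(C)-R(\CB)$ is at most $\PP\{C(X)\neq\CB(X)\}$, and it is the latter that we bound. Our basic condition is the following.

\begin{description}
\item[\normalfont\emph{Assumption} A1.] There is an affine function $\ell(x)=\ell_0+\sum_{j=1}^d\ell_jx_j$, with $\sum_{j=1}^d|\ell_j|=1$, such that $\CB(X)=\tilde C^{\mathrm{Bayes}}(X)=\one_{\{\ell(X)\geq0\}}$ almost surely.
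\end{description}

The two Bayes classifiers agree if $\PP\{\eta(X)=1/2\}=0$ and, for some $h_*>0$,
\begin{equation}\label{eq:noise}
\frac{2\tilde\eta(X)-1}{2\eta(X)-1}\geq h_*\quad\text{almost surely.}
\end{equation}
The noise conditions of \citet[Theorem~1(ii)]{CFS} give~\eqref{eq:noise} with $h_*=(1-2\rho^*)(1-a^*)$, in their notation. We will also refer to the margin condition
\begin{equation}\label{eq:margin}
\PP\{|2\eta(X)-1|\leq t\}\leq\kappa_1t^{\gamma_1}\quad\text{for all }t>0,
\end{equation}
where $\kappa_1,\gamma_1>0$. We say that the noise is \emph{$\rho$-bounded} if $\PP(\tilde Y\neq Y\mid X,Y)\leq\rho$ almost surely. The Massart model has $Y=\one_{\{\ell(X)\geq0\}}$ and $\rho$-bounded noise with $\rho<1/2$. It satisfies A1, \eqref{eq:noise} and~\eqref{eq:margin}, with $h_*=1-2\rho$ and $\kappa_1=\gamma_1=1$.

For $M\in\mathbb{N}$, let $\mathcal{G}_M=\{-M,\ldots,M\}^d$, so that binary features lie in $\mathcal{G}_1$. All our upper bounds are expressed through
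\[
K(a)=\bigl\{D\log(DM)\log(DM/a)\bigr\}^{1/2}+\log(DM/a),\qquad a\in(0,1].
\]
Running times count arithmetic operations, square roots, comparisons and random draws. For a classifier, we count all the work needed to produce a prediction from the training data and a test point.

\section{Pure regions for arbitrary feature distributions}\label{sec:pure}

In this section there are no labels. We are given points $x_1,\ldots,x_n\in\mathcal{G}_M$, not necessarily distinct, and a probability vector $\nu$ on $[n]$. We identify an open or closed halfspace $H\subseteq\mathbb{R}^d$ with the set $\{i:x_i\in H\}$.

\begin{theorem}\label{thm:pure}
Let $\epsilon,\delta\in(0,1/2]$ and $K=K(\epsilon\delta)$. There is a randomized algorithm that takes $x_1,\ldots,x_n$, $\nu$, $\epsilon$ and $\delta$, and returns $q\in[0,1]^n$ with the following property. For every halfspace $H$ with $\nu(H)\geq\epsilon$, with probability at least $e^{-c_1K}$,
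\[
\nu(q)\geq e^{-c_1K}\qquad\text{and}\qquad\nu(q\one_{H^c})\leq\delta\,\nu(q).
\]
For rational inputs, its running time is at most $e^{c_1K}$ times a polynomial in the input length.
\end{theorem}

It is easy to find a single point of $H$, by guessing. The content of the theorem is that the weight retained does not depend on $n$. When $n$ is a large enough power of $e^{K}$, the reweighted set is therefore big enough for its noisy labels to be averaged.

The algorithm has two stages. Each guesses at most
\[
k=\bigl\lceil\{D\log(DM)/\log(DM/(\epsilon\delta))\}^{1/2}\bigr\rceil
\]
points of $H$. Guessing has a cost exponential in $k$, and the remaining losses are exponential in $D/k$, up to logarithmic factors. Balancing the two gives the square root.

The first stage creates a margin. Set
\begin{gather*}
W=(DM)^D,\qquad \tau=\frac{1}{4DW^2},\qquad T=\lceil(2D+2)\log_2(DM)\rceil+3,\qquad\beta=16kDT,\\
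\gamma=\frac{1}{16\beta},\qquad\lambda=\{4(2kM+1)^d\}^{1/k},\qquad\Gamma=\lceil2^{k+3}\lambda/\epsilon\rceil .
\end{gather*}
For $\xi\in[0,1]^n$, let $\Sigma(\xi)=\tau I+\sum_i\xi_i\bar x_i\bar x_i^T$. If $\Sigma=GG^T$ is a Cholesky factorization, we call $u_i=\beta^{-1/2}G^{-1}\bar x_i$ the points \emph{whitened by} $(\Sigma,\beta)$. Thus $\|u_i\|\leq1$ if and only if $\bar x_i^T\Sigma^{-1}\bar x_i\leq\beta$. The first stage is as follows.

\begin{enumerate}
\item Draw $j$ uniformly from $[k]$, draw $j$ indices independently from $\nu$, and let $z$ be the sum of the corresponding vectors $\bar x_i$. For $A\subseteq[n]$, let $\mathcal{C}(A)$ be the polytope of probability vectors $\xi$ supported on $A$ with $\xi\leq\Gamma\nu$ and $\sum_i\xi_i\bar x_i=z/j$.
\item Let $A_0=[n]$. For $r=0,\ldots,T$, find $\xi^r\in\mathcal{C}(A_r)$ such that $\Sigma_r=\Sigma(\xi^r)$ satisfies
\begin{equation}\label{eq:design}
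\tr\{\Sigma_r^{-1}\Sigma(\xi)\}\leq8D\quad\text{for all }\xi\in\mathcal{C}(A_r),
\end{equation}
and set $A_{r+1}=\{i\in A_r:\bar x_i^T\Sigma_r^{-1}\bar x_i\leq\beta\}$. If some $\mathcal{C}(A_r)$ is empty, abandon the run and return $q=0$.
\item Draw $r$ uniformly from $\{0,\ldots,T-1\}$. Output $\xi=\xi^{r+1}$ and the points $u_i$ whitened by $(\Sigma_r,\beta)$.
\end{enumerate}

Condition~\eqref{eq:design} says that $\xi^r$ is an approximately D-optimal design \citep{KW}. The repeated removal of high-leverage points follows \citet{BFKV} and \citet{DV}. By construction, $\xi\leq\Gamma\nu$, and $\|u_i\|\leq1$ whenever $\xi_i>0$.

\begin{proposition}\label{prop:margin}
The first stage runs in polynomial time. If $\nu(H)\geq\epsilon$, then with probability at least $\epsilon^k2^{-k-2}/(kT)$ it is completed and there is a unit vector $v\in\mathbb{R}^D$ such that
\begin{equation}\label{eq:created}
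v^Tu_i>0\ \text{ for all }i\notin H\qquad\text{and}\qquad\xi(\{i:v^Tu_i\leq-\gamma\})\geq\gamma .
\end{equation}
\end{proposition}

The idea is that $k$ grid points have only $(2kM+1)^d$ possible sums, so a sum of points of $H$ can usually be written in many other ways. These representations are spread out enough that most of them survive the trimming. The mean of $\xi$ therefore stays inside $H$, and this forces $H$ to carry a non-negligible share of the variation in the normal direction. Slow growth of iterated sums is a familiar tool in additive combinatorics \citep{TV}, and a similar balance between $k$ and $d/k$ appears in the work of \citet{BFS} on set disjointness.

The second stage turns~\eqref{eq:created} into purity. Define the convex function
\[
F(\theta)=\sum_{i=1}^n\xi_i(\theta^Tu_i-1)_+,\qquad\theta\in\mathbb{R}^D .
\]
For $j=0,\ldots,k$, let $b_j=1+3j/\gamma$ and $a_j=\gamma\kappa(\delta/2)^{k-j}$, where $\kappa=(8b_k^D)^{-1/k}$. Draw $i_1,\ldots,i_k$ independently from $\xi$, and form the convex bodies
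\[
\mathcal{K}_j=\bigl\{\theta\in\mathbb{R}^D:\|\theta\|\leq b_j,\ F(\theta)\leq a_j,\ \theta^Tu_{i_l}\geq-1\text{ for all }l\in[k]\bigr\}.
\]
Each of them contains the unit ball. Draw $j$ uniformly from $\{0,\ldots,k-1\}$, draw $\theta$ approximately uniformly from $\mathcal{K}_{j+1}$, and return
\begin{equation}\label{eq:q}
q_i=\frac{\xi_i(\theta^Tu_i-1)_+}{b_k\Gamma\nu_i},
\end{equation}
with $q_i=0$ if $\xi_i=0$.

\begin{proposition}\label{prop:body}
Suppose that~\eqref{eq:created} holds, and let
\[
\Theta=\Bigl\{\theta:F(\theta)\geq a_0,\ \sum_{i\notin H}\xi_i(\theta^Tu_i-1)_+\leq\delta F(\theta)\Bigr\}.
\]
With probability at least $\gamma^k/(2k)$ over $i_1,\ldots,i_k$ and $j$,
\[
\frac{\vol(\Theta\cap\mathcal{K}_{j+1})}{\vol(\mathcal{K}_{j+1})}\geq\frac{\gamma a_0}{4b_k^{D/k}} .
\]
\end{proposition}

To see why this should hold, move a point of $\mathcal{K}_j$ in the direction $-v$. The contribution to $F$ from outside $H$ cannot increase. For most starting points, the guessed constraints ensure that the contribution from $H$ soon becomes much larger. If $\mathcal{K}_{j+1}$ is not much bigger than $\mathcal{K}_j$, then a random point of $\mathcal{K}_{j+1}$ has a reasonable chance of being one of these translates.

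\section{Risk bounds and their cost}\label{sec:risk}

\subsection{Linear decision boundaries}\label{sec:linear}

The following is our main result.

\begin{theorem}\label{thm:linear}
Let $\epsilon\in(0,1/2]$, $h\in(0,1]$, $M\in\mathbb{N}$ and $\zeta=c_2\epsilon/\{D^2\log(DM)\}$. Assume \emph{A1}, and that
\[
\PP\{|2\tilde\eta(X)-1|<h\}\leq\zeta .
\]
Suppose also that one of the following holds:

(i) $X\in\mathcal{G}_M$ almost surely;

(ii) $M=B^2$ for some $B\in\mathbb{N}$ with $\PP(\|X\|_\infty>B)\leq\zeta$ and $\PP\{|\ell(X)|<2/B\}\leq\zeta h$.

\noindent In each case there is a classifier $\hat C$, depending only on $d$, $M$, $\epsilon$ and $h$, with sample size and running time at most $\exp\{c_3K(\epsilon h)\}$, such that
\[
R(\hat C)-R(\CB)\leq\PP\{\hat C(X)\neq\CB(X)\}\leq\epsilon .
\]
\end{theorem}

In case (i) there is no condition on the coefficients of $\ell$ or on the distribution of $X$ over the grid. Both $h$ and $M$ enter the exponent only through their logarithms, which gives the following consequence.

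\begin{corollary}\label{cor:rates}
Let $d\geq2$ and $\epsilon\in[e^{-d},1/2]$, and assume \emph{A1}, \eqref{eq:noise} and~\eqref{eq:margin}.

(i) If $X\in\{0,1\}^d$, then excess risk $\epsilon$ is attained with sample size and running time
\[
\exp\bigl[O\bigl(\{d\log d\,\log(d/\epsilon)\}^{1/2}\bigr)\bigr].
\]

(ii) If $\PP(\|X\|_\infty>1/t)+\PP\{|\ell(X)|<t\}\leq d^{\kappa_2}t^{\gamma_2}$ for some $\kappa_2,\gamma_2>0$ and all $t>0$, then excess risk $\epsilon$ is attained with sample size and running time $\exp[O\{d^{1/2}\log(d/\epsilon)\}]$.

\noindent The classifiers and the implied constants depend on $h_*,\kappa_1,\gamma_1$ and, in (ii), on $\kappa_2,\gamma_2$.
\end{corollary}

The anti-concentration in (ii) is needed in one direction only. It holds whenever $\ell(X)$ has a density bounded by a polynomial in $d$. For instance, the whole condition holds if $X$ is an arbitrary random vector in $[-1,1]^d$ plus independent Gaussian measurement error with covariance $d^{-10}I$.

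We now describe the classifier. It maintains a vector $p\in\mathbb{R}^n$ of fitted values for $2\tilde\eta-1$ at the design points, and repeatedly tests the residuals. Suppose that the fitted values are clearly positive on a set that contains many points with $\ell<0$. Theorem~\ref{thm:pure} then produces a region within this set on which the average signal is at most slightly positive, and so the error is detected. The updating scheme is of the kind used by \citet{TTV} and in multicalibration \citep{HKRR}.

Let $\epsilon_1=\epsilon/8$ and $\beta_0=4DT$, and set
\[
h_0=\frac{h}{16\beta_0},\quad \kappa_0=e^{-c_1K(\epsilon_1h_0/2)},\quad\alpha=\frac{\epsilon_1h_0\kappa_0}{6D^{1/2}},\quad S=\lceil\alpha^{-2}\rceil+1,\quad N_0=\Bigl\lceil\frac{\log(S/\epsilon_1)}{\kappa_0}\Bigr\rceil .
\]

\begin{enumerate}
\item \emph{Data.} Let $V_i=Z_i(2\tilde Y_i-1)/\epsilon_1$, where the $Z_i$ are independent Bernoulli variables with mean $\epsilon_1$. Draw $i^*$ uniformly from $[n]$, replace $X_{i^*}$ by the test point, and set $V_{i^*}=0$. In case (i), let $x_i=X_i$. In case (ii), let $x_i$ be $BX_i$ rounded to a nearest integer vector if $\|X_i\|_\infty\leq B$, and otherwise set $x_i=0$ and $V_i=0$.
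\item \emph{Tests.} Given $p$, let $I_+=\{i:p_i>h_0\}$, $I_-=\{i:p_i<-h_0\}$ and $I_0=\{i:|p_i|\leq h_0\}$. Form a family $\mathcal{Q}(p)\subseteq[-1,1]^n$ as follows, ignoring any of these sets that is empty.
\begin{itemize}
\item Run the algorithm of Theorem~\ref{thm:pure} independently $N_0$ times, with $\nu$ uniform on $I_+$ and parameters $(\epsilon_1,h_0/2)$. Include $-q$ for each output $q$.
\item Do the same for $I_-$, but include $+q$.
\item With $\nu$ uniform on $I_0$, let $A_0=I_0$, $\Sigma_r=\Sigma(\nu\one_{A_r})$ and $A_{r+1}=\{i\in A_r:\bar x_i^T\Sigma_r^{-1}\bar x_i\leq\beta_0\}$. For each $r<T$, whiten the points by $(\Sigma_r,\beta_0)$. Include each of the $D$ coordinates of $(u_i\one_{\{i\in A_{r+1}\}})_{i\in[n]}$, with both signs.
\end{itemize}
\item \emph{Updates.} Start from $p=0$. In each of at most $S$ rounds, generate $\mathcal{Q}(p)$ with fresh randomness. If some $q\in\mathcal{Q}(p)$ has $\av{q(V-p)}\geq2\alpha$, replace $p$ by $p+\alpha q$ for the first such $q$. Otherwise stop.
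\item \emph{Prediction.} Assign the test point to class 1 if $p_{i^*}>0$, and to class 0 otherwise.
\end{enumerate}

Hiding most of the labels in Step 1 makes the test point look like a typical design point. We therefore never need to extend the weights $q$ beyond the sample.

\subsection{Polyhedral decision boundaries}

The complement of a polyhedron is a union of halfspaces, so Theorem~\ref{thm:pure} also finds regions outside a polyhedron.

\begin{theorem}\label{thm:poly}
Let $X\in\mathcal{G}_M$ have any distribution, and let $Y=\one_{\{X\in\mathcal{P}\}}$, where $\mathcal{P}$ is an intersection of $s$ halfspaces. Suppose that the noise is $\rho$-bounded with $\rho\in[0,1/2)$, and let $\epsilon\in(0,1/2]$. There is a classifier $\hat C$, depending only on $d$, $M$, $s$, $\rho$ and $\epsilon$, with sample size and running time at most $\exp\{c_4K(\epsilon/s)\}$, such that $\tilde R(\hat C)\leq\rho+\epsilon$.
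\end{theorem}

For heterogeneous noise, this is the weaker type of guarantee discussed in Example~\ref{ex:rare}. If every label is flipped with probability exactly $\rho$, however, then $\tilde R=\rho+(1-2\rho)R$, so $R(\hat C)\leq\epsilon/(1-2\rho)$. In particular, take $\rho=0$ and let $s$ and $1/\epsilon$ be polynomial in $d$. Then intersections of $s$ halfspaces on $\{0,1\}^d$ can be learned under every distribution in time $\exp\{O(d^{1/2}\log d)\}$. The bound of \citet{APS} is subexponential only for $s=O(\log d/\log\log d)$, and that of \citet{PV} only for margins of at least $e^{-o(d)}$. Our exponent matches the statistical query lower bound of \citet{KS} up to logarithmic factors.

\subsection{A lower bound}\label{sec:lower}

A \emph{statistical query} algorithm \citep{Kearns} adaptively chooses functions $\phi:\mathbb{R}^d\times\{0,1\}\to[-1,1]$. For each one it receives a number within a given tolerance of $\EE\phi(X,\tilde Y)$, and it must succeed for all such answers. A tolerance $t$ corresponds to an average of about $t^{-2}$ observations. We allow the algorithm to be randomized, to know the distribution of $X$, and to perform unlimited computation.

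\begin{theorem}\label{thm:lower}
For each $\rho\in(0,1/2)$ there exists $d_0$ with the following property. Let $d\geq d_0$ and $\epsilon\in[e^{-d},d^{-1/4}/4]$, and set
\[
Q=\exp\biggl[c_5\rho^2\Bigl\{\frac{d\log(1/\epsilon)}{\log d}\Bigr\}^{1/2}\biggr].
\]
There is a distribution for $X$ on $\{0,1\}^d$ such that no algorithm making at most $Q$ statistical queries, each of tolerance at least $1/Q$, has excess risk at most $\epsilon$ in every Massart model with this feature distribution and $\rho$-bounded noise.
\end{theorem}

As in \citet{KS}, \citet{DK} and \citet{NT}, the hard halfspaces come from polynomial boundaries in fewer variables. Ours is the event that several hidden sums of bits all equal their means. We choose the noise to remove the low frequencies from the indicator of each such equality. This changes the indicator only slightly, so a small noise rate suffices, but it makes the regression functions of different models almost uncorrelated. Multiplying over the hidden sums gives the dependence on $\epsilon$. The proof ends with a second-moment argument of the type introduced by \citet{BFJKMR}.

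\section{Comparison of the bounds}\label{sec:comp}

The classifier of Section~\ref{sec:linear} uses the labels only through the averages $\av{qV}$. If the distribution of $X$ on $\{0,1\}^d$ is known, we can take its support as the design and replace uniform weights by that distribution. Each $\av{qV}$ is then replaced by the query $\phi(x,y)=q(x)(2y-1)$ with tolerance $\alpha$, which is the only accuracy that the proof uses. Hence Theorems~\ref{thm:linear} and~\ref{thm:lower} bound the same quantity. Let $Q^*$ be the least $Q$ such that $Q$ queries of tolerance $1/Q$ give excess risk $\epsilon$ in the Massart model, for every known distribution on $\{0,1\}^d$. For fixed $\rho\in(0,1/2)$, large $d$ and $e^{-d}\leq\epsilon\leq d^{-1/4}/4$,
\[
\Bigl\{\frac{d\log(1/\epsilon)}{\log d}\Bigr\}^{1/2}\ \lesssim\ \log Q^*\ \lesssim\ \{d\log d\,\log(1/\epsilon)\}^{1/2},
\]
with constants depending only on $\rho$. For homogeneous noise, by contrast, polynomial time suffices.

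Several limitations remain. The lower bound applies to statistical query algorithms, and not to all algorithms. It does not cover constant $\epsilon$, where the known lower bounds remain quasi-polynomial. Our upper bounds grow with $\log M$, so they do not cover every distribution on $\mathbb{R}^d$ uniformly. Finally, $\hat C$ is not itself a linear classifier, and it is not intended for practical use.

\appendix

\section{Proofs}

\subsection{Proofs from Section~\ref{sec:pure}}

We begin with three lemmas, the first of which is classical.

\begin{lemma}\label{lem:weights}
For every halfspace $H$ there is $w\in\mathbb{R}^D$ with $\|w\|_\infty\leq W$ such that $w^T\bar x\leq-1$ on $\mathcal{G}_M\cap H$ and $w^T\bar x\geq1$ on $\mathcal{G}_M\setminus H$.
\end{lemma}

\begin{proof}
Since $\mathcal{G}_M$ is finite, we can shift the boundary slightly and rescale to see that the stated inequalities define a non-empty polyhedron. The vectors $\bar x$ span $\mathbb{R}^D$, so this polyhedron has a vertex. By Cramer's rule, each coordinate of the vertex is a ratio of integer determinants, with numerator at most $D!M^D\leq W$ in absolute value.
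\end{proof}

\begin{lemma}\label{lem:trim}
Let $\beta'>0$, let $\xi^0,\ldots,\xi^T$ be non-negative vectors of total weight at most 1, and let $\Sigma_r=\Sigma(\xi^r)$. Suppose that $\|w\|_\infty\leq W$, and that $t_i=w^T\bar x_i$ satisfies $\xi^r(t^2)\geq1/2$ for every $r$. Then there are $r<T$, a unit vector $v$ and $c>0$ such that the points whitened by $(\Sigma_r,\beta')$ satisfy $v^Tu_i=ct_i$ for all $i$, and
\[
\sum_i\xi_i^{r+1}(v^Tu_i)^2\geq\frac{1}{4\beta'} .
\]
\end{lemma}

\begin{proof}
Let $\sigma_r=w^T\Sigma_rw=\tau\|w\|^2+\xi^r(t^2)$. Since $\tau\|w\|^2\leq1/4$ and $|t_i|\leq DMW$,
\[
1/2\leq\sigma_r\leq2(DM)^{2D+2}\leq2^{T-2}.
\]
Hence $\sigma_{r+1}\geq\sigma_r/2$ for some $r<T$. For this $r$, we have $\xi^{r+1}(t^2)\geq\sigma_{r+1}/2\geq\sigma_r/4$. Writing $\Sigma_r=GG^T$, take $v=\sigma_r^{-1/2}G^Tw$ and $c=(\beta'\sigma_r)^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:sums}
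Let $\mu$ be a probability vector on $[n]$, and let $\pi_j$ be the mass function of $\bar x_{i_1}+\cdots+\bar x_{i_j}$ when the indices are drawn independently from $\mu$. There exist $j\in[k]$ and a set $\mathcal{Z}$ with $\pi_j(\mathcal{Z})\geq2^{-k-2}$ such that the following holds. For each $z\in\mathcal{Z}$, there is an exchangeable distribution $P_z$ on the $j$-tuples with sum $z$ whose one-dimensional marginal is at most $2^{k+2}\lambda\mu$.
\end{lemma}

\begin{proof}
Let $\pi_0$ be the point mass at zero. Call a tuple $(i_1,\ldots,i_j)$ with sum $z$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
\pi_{j-1}(z-\bar x_{i_l})\leq\lambda\pi_j(z)\quad\text{for every }l\in[j].
\end{equation}
Draw $k$ indices independently from $\mu$, and let $z_J=\sum_{l\in J}\bar x_{i_l}$ for $J\subseteq[k]$. The sum $z_{[k]}$ takes at most $(2kM+1)^d=\lambda^k/4$ values. Therefore $\lambda^k\pi_k(z_{[k]})\geq2$ with probability at least $1/2$.

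On this event, choose $J$ to maximize $\lambda^{|J|}\pi_{|J|}(z_J)$. The empty set has value 1, so $J$ is not empty. Comparing $J$ with each $J\setminus\{l\}$ shows that the tuple indexed by $J$ is balanced. By a union bound over the subsets of $[k]$, there is a $j\in[k]$ for which a random $j$-tuple is balanced with probability at least $2^{-k-1}$.

Let $\mathcal{Z}$ consist of those $z$ with $\pi_j(z)>0$ for which the conditional probability of being balanced, given the sum $z$, is at least $2^{-k-2}$. Then $\pi_j(\mathcal{Z})\geq2^{-k-1}-2^{-k-2}=2^{-k-2}$. For $z\in\mathcal{Z}$, let $P_z$ be the law of the tuple given that it is balanced and has sum $z$. This law is exchangeable. If $P_z(i_1=i)>0$, then $i$ occurs in a balanced tuple with sum $z$, so~\eqref{eq:balanced} gives
\[
P_z(i_1=i)\leq2^{k+2}\,\frac{\mu_i\pi_{j-1}(z-\bar x_i)}{\pi_j(z)}\leq2^{k+2}\lambda\mu_i.\qedhere
\]
\end{proof}

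\begin{proof}[Proof of Proposition~\ref{prop:margin}]
\emph{Part 1: computation.} To obtain~\eqref{eq:design}, start from a vertex $\xi$ of $\mathcal{C}(A_r)$. Use linear programming to find a vertex $\xi'$ that maximizes $\tr\{\Sigma(\xi)^{-1}\Sigma(\xi')\}$. If the maximum exceeds $8D$, replace $\xi$ by $(1-1/D)\xi+\xi'/D$ and repeat. Let $e_1,\ldots,e_D>0$ be the eigenvalues of $\Sigma(\xi)^{-1}\Sigma(\xi')$. Each replacement multiplies $\det\Sigma(\xi)$ by
\[
\prod_{l=1}^D\Bigl(1-\frac1D+\frac{e_l}{D}\Bigr)\geq\Bigl(1-\frac1D\Bigr)^D\,\frac1D\sum_{l=1}^De_l>2 .
\]
The determinant always lies between $\tau^D$ and $(1+DM^2)^D$, so the number of replacements is polynomial in $D$ and $\log M$. Every iterate is a combination of polynomially many vertices of $\mathcal{C}(A_r)$, and so has polynomial length.

\emph{Part 2: the polytopes are non-empty.} Apply Lemma~\ref{lem:sums} to $\mu=\nu(\cdot\mid H)\leq\nu/\epsilon$. With probability at least $\epsilon^k2^{-k-2}/k$, Step 1 selects the $j$ of that lemma, draws all its indices from $H$, and obtains $z\in\mathcal{Z}$. We work on this event, and show by induction that
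\begin{equation}\label{eq:survive}
P_z(i_1,\ldots,i_j\in A_r)\geq1-\frac{r}{2T},\qquad r=0,\ldots,T .
\end{equation}
This is clear for $r=0$. Given~\eqref{eq:survive} for some $r\leq T$, let $\xi^*$ be the law of $i_1$ under $P_z$, conditional on $i_1,\ldots,i_j\in A_r$. The conditioning event has probability at least $1/2$, so $\xi^*\leq2^{k+3}\lambda\mu\leq\Gamma\nu$. By exchangeability, $\sum_i\xi_i^*\bar x_i=z/j$. Thus $\xi^*\in\mathcal{C}(A_r)$, and this polytope is non-empty. By~\eqref{eq:design} and Markov's inequality,
\[
\xi^*(A_r\setminus A_{r+1})\leq\frac1\beta\sum_i\xi_i^*\bar x_i^T\Sigma_r^{-1}\bar x_i\leq\frac{8D}{\beta}=\frac{1}{2kT}.
\]
A union bound over the $j\leq k$ coordinates completes the induction.

\emph{Part 3: the margin.} Take $w$ from Lemma~\ref{lem:weights}, and let $t_i=w^T\bar x_i$. Then $\xi^r(t^2)\geq1$ for all $r$, so Lemma~\ref{lem:trim} applies with $\beta'=\beta$. Step 3 selects the resulting $r$ with probability $1/T$. In that case, let $g_i=v^Tu_i=ct_i$, which is positive for $i\notin H$. Since $|g|\leq1$ on the support of $\xi$, we have $\xi(|g|)\geq\xi(g^2)\geq1/(4\beta)$. Moreover $\xi(g)=cw^Tz/j<0$, because $z$ is a sum over points of $H$. Hence
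\[
2\gamma=\frac{1}{8\beta}\leq\xi\{(-g)_+\}\leq\gamma+\xi(\{i:g_i\leq-\gamma\}),
\]
which proves~\eqref{eq:created}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:body}]
Let $E=\{i:v^Tu_i\leq-\gamma\}$, and let $\omega$ be the volume of the unit ball in $\mathbb{R}^D$. With probability at least $\gamma^k$, all of $i_1,\ldots,i_k$ lie in $E$. We condition on this, so that they are independent draws from $\xi(\cdot\mid E)$.

Call $\theta$ \emph{exceptional} if $\xi(\{i:\theta^Tu_i\geq-1\}\mid E)<\kappa$. A fixed exceptional $\theta$ lies in $\mathcal{K}_k$ with probability at most $\kappa^k$. The exceptional part of $\mathcal{K}_k$ therefore has expected volume at most $\kappa^kb_k^D\omega=\omega/8$. With probability at least $1/2$, its volume is at most $\omega/4$. The bodies are nested and contain the unit ball, so on this event at least three quarters of each $\mathcal{K}_j$ is not exceptional.

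Since $\vol(\mathcal{K}_k)\leq b_k^D\vol(\mathcal{K}_0)$, there is a $j<k$ with
\begin{equation}\label{eq:growth}
\vol(\mathcal{K}_{j+1})\leq b_k^{D/k}\vol(\mathcal{K}_j),
\end{equation}
and the algorithm selects it with probability $1/k$. Fix this $j$ and a non-exceptional $\theta\in\mathcal{K}_j$. For $t\in[0,3/\gamma]$, put $\theta_t=\theta-tv$.

The function $t\mapsto F(\theta_t)$ is 1-Lipschitz, and $F(\theta_0)\leq a_j$. If $i\in E$ and $\theta^Tu_i\geq-1$, then $\theta_{3/\gamma}^Tu_i-1\geq1$. Such indices have weight at least $\gamma\kappa$, so
\[
F(\theta_{3/\gamma})\geq\gamma\kappa=a_k\geq a_{j+1}=2a_j/\delta .
\]
Hence the set of $t$ with $a_j/\delta\leq F(\theta_t)\leq2a_j/\delta$ has Lebesgue measure at least $a_j/\delta\geq a_0$.

For each such $t$, we claim that $\theta_t\in\Theta\cap\mathcal{K}_{j+1}$. First, $\|\theta_t\|\leq b_{j+1}$ and $F(\theta_t)\leq a_{j+1}$. Also $\theta_t^Tu_{i_l}\geq\theta^Tu_{i_l}\geq-1$, because $i_l\in E$. Thus $\theta_t\in\mathcal{K}_{j+1}$. Next, $F(\theta_t)\geq a_0$, and since $v^Tu_i>0$ for $i\notin H$,
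\[
\sum_{i\notin H}\xi_i(\theta_t^Tu_i-1)_+\leq F(\theta)\leq a_j\leq\delta F(\theta_t).
\]
This proves the claim. By Fubini's theorem and translation invariance,
\[
\frac34a_0\vol(\mathcal{K}_j)\leq\int_0^{3/\gamma}\!\!\int_{\mathcal{K}_j}\one_{\{\theta-tv\in\Theta\cap\mathcal{K}_{j+1}\}}\,d\theta\,dt\leq\frac3\gamma\vol(\Theta\cap\mathcal{K}_{j+1}).
\]
The result now follows from~\eqref{eq:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pure}]
We use the following sampling result \citep{DFK,KLS}. Suppose that a convex body in $\mathbb{R}^D$ contains the unit ball, lies in the concentric ball of radius $b$, and is given by a membership oracle. Then one can draw a point whose law is within total variation distance $t$ of the uniform distribution on the body, using a number of operations and oracle calls that is polynomial in $D$, $b$ and $1/t$. We apply this to $\mathcal{K}_{j+1}$ with $t=\gamma a_0b_k^{-D/k}/8$, and return $q=0$ if the point drawn is outside the body.

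The weights~\eqref{eq:q} lie in $[0,1]$, since $\xi\leq\Gamma\nu$ and $\theta^Tu_i\leq b_k$ on the support of $\xi$. By Propositions~\ref{prop:margin} and~\ref{prop:body}, we have $\theta\in\Theta$ with probability at least
\begin{equation}\label{eq:success}
\frac{\epsilon^k}{2^{k+2}kT}\cdot\frac{\gamma^k}{2k}\cdot\frac{\gamma a_0}{8b_k^{D/k}} .
\end{equation}
In that case $\nu(q)=F(\theta)/(b_k\Gamma)\geq a_0/(b_k\Gamma)$ and $\nu(q\one_{H^c})\leq\delta\nu(q)$.

Finally, write $L=\log(DM)$ and $\Lambda=\log\{DM/(\epsilon\delta)\}\geq L$. Since $k\leq D^{1/2}+1$, the logarithms of $T$, $\beta$, $1/\gamma$, $b_k$ and $2kM+1$ are all $O(L)$. Hence $\log\Gamma$, $\log(1/a_0)$, $\log(1/t)$ and minus the logarithm of~\eqref{eq:success} are all $O(k\Lambda+DL/k)$. By the choice of $k$, both $k\Lambda$ and $DL/k$ are at most $K$.
\end{proof}

\subsection{Proofs of the upper bounds in Section~\ref{sec:risk}}

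The next lemma analyses the updates in Step 3 of the classifier, for a fixed design and a general rule for generating tests.

\begin{lemma}\label{lem:update}
Let $V_1,\ldots,V_n$ be independent, with $|V_i|\leq1/\epsilon_1$ and $\EE V_i=f_i\in[-1,1]$. Suppose that $\mathcal{Q}(p)\subseteq[-1,1]^n$ has at most $N\geq2$ elements, and is determined by $p$ and by randomness independent of $V$. If $S=\lceil\alpha^{-2}\rceil+1$ and
\begin{equation}\label{eq:n}
n\geq2(\alpha\epsilon_1)^{-2}\log(4N^S/\epsilon_1),
\end{equation}
then, with probability at least $1-\epsilon_1$, the procedure stops in a round in which $\av{q(f-p)}<3\alpha$ for every $q\in\mathcal{Q}(p)$.
\end{lemma}

\begin{proof}
Draw the randomness for all $S$ rounds in advance, and condition on it. Consider every test that could be generated under some sequence of choices of updates. This collection does not depend on $V$, and has at most $N+\cdots+N^S\leq2N^S$ elements. By Hoeffding's inequality, all of them satisfy $|\av{q(V-f)}|\leq\alpha$, except with probability $4N^S\exp(-n\alpha^2\epsilon_1^2/2)\leq\epsilon_1$.

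On this event each update has $\av{q(f-p)}\geq\alpha$, so it reduces $\av{(f-p)^2}$ by at least $2\alpha^2-\alpha^2\av{q^2}\geq\alpha^2$. The initial value is at most 1, so there are fewer than $S$ updates. In the final round, every test has $\av{q(V-p)}<2\alpha$, and hence $\av{q(f-p)}<3\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Since $\beta_0=O\{D^2\log(DM)\}$, we can choose $c_2$ so that $\zeta\leq\epsilon_1/(96\beta_0)$. Let $N=2N_0+2DT$. Let $n$ be the least integer that satisfies both~\eqref{eq:n} and $n\geq(\zeta h)^{-2}\log(2/\epsilon_1)$. As $K(\epsilon_1h_0/2)=O\{K(\epsilon h)\}$, the quantities $N$, $S$, $n$ and the running time are all $\exp[O\{K(\epsilon h)\}]$.

\emph{Part 1: removing the test point.} Consider the \emph{unmodified} experiment, in which $X_{i^*}$ and $V_{i^*}$ are not replaced in Step 1. The joint law of $i^*$ and $(X_i,V_i)_{i\in[n]}$ in the actual experiment equals their law in the unmodified experiment conditional on $Z_{i^*}=0$. This event has probability $1-\epsilon_1$, so the two laws are within total variation distance $\epsilon_1$. In the unmodified experiment, $i^*$ is independent of the data and of the final vector $p$. Therefore
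\begin{equation}\label{eq:transfer}
\PP\{\hat C(X)\neq\CB(X)\}\leq\epsilon_1+\EE\Bigl[\frac1n\bigl|\{i:\one_{\{p_i>0\}}\neq\CB(X_i)\}\bigr|\Bigr],
\end{equation}
where the expectation refers to the unmodified experiment. We work in that experiment from now on.

\emph{Part 2: the design.} In case (ii), call $i$ \emph{truncated} if $\|X_i\|_\infty>B$. Given the design, the $V_i$ are independent. Their means are $f_i=2\tilde\eta(X_i)-1$, except that $f_i=0$ for truncated indices.

In case (i), take $w$ from Lemma~\ref{lem:weights} with $H=\{\ell<0\}$. In case (ii), we may suppose that $|\ell_0|\leq B+2$. Indeed, reducing $|\ell_0|$ to this value preserves the sign of $\ell$ on $[-B,B]^d$ and leaves $|\ell|\geq2$ there. Take $w=(\ell_1,\ldots,\ell_d,B\ell_0)^T$. Then $\|w\|_\infty\leq3M\leq W$, and $|w^T\bar x_i-B\ell(X_i)|\leq1/2$ unless $i$ is truncated.

Put $t_i=w^T\bar x_i$, and define
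\[
\mathcal{W}=\{i:|f_i|<h\},\qquad\mathcal{N}=\{i\text{ not truncated}:|t_i|<1\}.
\]
The set $\mathcal{W}$ contains all truncated indices. In case (i), $\mathcal{N}$ is empty, while in case (ii), $i\in\mathcal{N}$ implies $|\ell(X_i)|<2/B$. By A1, almost surely,
\begin{equation}\label{eq:signs}
f_it_i\geq0\ \text{ for }i\notin\mathcal{N},\qquad\CB(X_i)=\one_{\{t_i>0\}}\text{ and }|t_i|\geq1\ \text{ for }i\notin\mathcal{W}\cup\mathcal{N}.
\end{equation}
We have $\PP(i\in\mathcal{W})\leq2\zeta$ and $\PP(i\in\mathcal{N})\leq\zeta h$. By Hoeffding's inequality, with probability at least $1-\epsilon_1$,
\begin{equation}\label{eq:few}
\av{\one_{\mathcal{W}}}\leq4\zeta\qquad\text{and}\qquad\av{\one_{\mathcal{N}}}\leq2\zeta h .
\end{equation}
We fix a design that satisfies~\eqref{eq:signs} and~\eqref{eq:few}.

\emph{Part 3: detecting errors.} Call $p$ \emph{inaccurate} if one of the sets
\begin{equation}\label{eq:three}
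I_+\cap\{i:t_i\leq-1\},\qquad I_-\cap\{i:t_i\geq1\},\qquad I_0
\end{equation}
has at least $\epsilon_1n$ elements. We show that, for any fixed inaccurate $p$, with probability at least $1-\epsilon_1/S$ some $q\in\mathcal{Q}(p)$ has $\av{q(f-p)}\geq3\alpha$.

Suppose that the first set is large. Let $\nu$ be uniform on $I_+$, and let $H=\{x:w^T\bar x\leq-1\}$. Then $\nu(H)\geq\epsilon_1$. Except with probability $(1-\kappa_0)^{N_0}\leq\epsilon_1/S$, one of the $N_0$ runs returns $q$ with $\nu(q)\geq\kappa_0$ and $\nu(q\one_{H^c})\leq h_0\nu(q)/2$. Now $p>h_0$ on $I_+$, while $f\leq0$ on $H$ and $f\leq1$ everywhere. Since $q$ vanishes outside $I_+$,
\[
\av{-q(f-p)}=\frac{|I_+|}{n}\,\nu\{q(p-f)\}\geq\frac{\epsilon_1h_0\kappa_0}{2}\geq3\alpha .
\]
The second set is treated in the same way, with the signs reversed.

Now suppose that $I_0$ is large, and let $\nu$ be uniform on $I_0$. By~\eqref{eq:few} and the choice of $c_2$,
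\[
\nu(\mathcal{W})\leq\frac{1}{24\beta_0},\qquad\nu(\mathcal{N})\leq\frac{h}{24\beta_0}.
\]
Since $\sum_{i\in A_r}\nu_i\bar x_i^T\Sigma_r^{-1}\bar x_i\leq D$, we have $\nu(A_r\setminus A_{r+1})\leq D/\beta_0=1/(4T)$. Thus $\nu(A_r)\geq3/4$ for $r\leq T$, and~\eqref{eq:signs} gives $\nu(t^2\one_{A_r})\geq1/2$. Apply Lemma~\ref{lem:trim} with $\xi^r=\nu\one_{A_r}$ and $\beta'=\beta_0$, and set $g_i=v^Tu_i\one_{\{i\in A_{r+1}\}}$. Then $|g|\leq1$ and $\nu(|g|)\geq\nu(g^2)\geq1/(4\beta_0)$. By~\eqref{eq:signs}, $fg\geq0$ outside $\mathcal{N}$, and $fg\geq h|g|$ outside $\mathcal{W}\cup\mathcal{N}$. Hence
\[
\nu(fg)\geq h\Bigl(\frac{1}{4\beta_0}-\frac{2}{24\beta_0}\Bigr)-\frac{h}{24\beta_0}=2h_0 .
\]
As $|p|\leq h_0$ on $I_0$, it follows that $\av{g(f-p)}\geq\epsilon_1h_0$. The vector $g$ is a linear combination of $D$ tests in $\mathcal{Q}(p)$, with coefficients whose absolute values sum to at most $D^{1/2}$. One of these tests, or its negative, therefore has $\av{q(f-p)}\geq\epsilon_1h_0/D^{1/2}\geq3\alpha$.

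\emph{Part 4: conclusion.} Each round uses fresh randomness. By Part 3, except with probability $\epsilon_1$, every round that starts from an inaccurate $p$ generates a test with $\av{q(f-p)}\geq3\alpha$. Together with Lemma~\ref{lem:update}, this shows that the final $p$ is inaccurate with probability at most $2\epsilon_1$. By~\eqref{eq:signs}, every misclassified index lies in $\mathcal{W}\cup\mathcal{N}$ or in one of the sets~\eqref{eq:three}. If $p$ is not inaccurate, the proportion misclassified is therefore at most $3\epsilon_1+6\zeta\leq4\epsilon_1$. Allowing for the failure of~\eqref{eq:few}, the right-hand side of~\eqref{eq:transfer} is at most $\epsilon_1+4\epsilon_1+2\epsilon_1+\epsilon_1=\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rates}]
By~\eqref{eq:noise} and~\eqref{eq:margin}, we may take $h=\min\{1,h_*(\zeta/\kappa_1)^{1/\gamma_1}\}$ in Theorem~\ref{thm:linear}. For (i), take $M=1$. Then $\log\{D/(\epsilon h)\}=O\{\log(d/\epsilon)\}=O(d)$, so the first term of $K(\epsilon h)$ dominates. For (ii), both $1/\zeta$ and $1/h$ are bounded by polynomials in $d$, $1/\epsilon$ and $\log B$. The conditions of Theorem~\ref{thm:linear}(ii) therefore hold with $B=\lceil(d/\epsilon)^C\rceil$ for a sufficiently large constant $C$. This gives $K(\epsilon h)=O\{d^{1/2}\log(d/\epsilon)\}$.
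\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Let $h=1-2\rho$ and $f_i=2\tilde\eta(X_i)-1$. Then $f_i\geq h$ if $X_i\in\mathcal{P}$, and $f_i\leq-h$ otherwise. Keep $\epsilon_1=\epsilon/8$, but now set
\[
\kappa_0=\exp\bigl[-c_1K\{\epsilon_1^2/(4s)\}\bigr],\qquad\alpha=\epsilon_1^2\kappa_0/6,
\]
and define $S$ and $N_0$ from these as before. We use Steps 1 and 3 of the classifier in Section~\ref{sec:linear}, with different tests. Let $I=\{i:p_i>-h+\epsilon_1\}$. The family $\mathcal{Q}(p)$ consists of $\one_{I^c}$ and, if $I$ is non-empty, the negatives of $N_0$ outputs from Theorem~\ref{thm:pure}. These are run with $\nu$ uniform on $I$ and parameters $(\epsilon_1/s,\epsilon_1/4)$. We predict class 1 if $i^*\in I$ at the end. With $n$ the least integer satisfying~\eqref{eq:n} for $N=N_0+1$, the sample size and running time are as claimed.

We again work in the unmodified experiment. Suppose that at least $\epsilon_1n$ indices in $I$ have $X_i\notin\mathcal{P}$. Then the complement $H$ of one of the $s$ halfspaces has $\nu(H)\geq\epsilon_1/s$. Since $f\leq-h+2\one_{H^c}$, a successful run gives $\nu(qf)\leq(-h+\epsilon_1/2)\nu(q)$, and hence $\av{-q(f-p)}\geq\epsilon_1^2\kappa_0/2=3\alpha$. Arguing as in Part 4 above, with probability at least $1-2\epsilon_1$ the final $p$ satisfies
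\[
\frac1n|\{i\in I:X_i\notin\mathcal{P}\}|<\epsilon_1\qquad\text{and}\qquad\av{f\one_{I^c}}<(-h+\epsilon_1)\av{\one_{I^c}}+3\alpha .
\]
On this event,
\[
\Bigl\langle\frac{1-f}{2}\one_I+\frac{1+f}{2}\one_{I^c}\Bigr\rangle\leq\rho\av{\one_I}+\epsilon_1+\rho\av{\one_{I^c}}+\frac{\epsilon_1+3\alpha}{2}\leq\rho+2\epsilon_1 .
\]
The $i$th term in the average on the left is the conditional probability that the prediction at $X_i$ differs from a fresh noisy label. The argument for~\eqref{eq:transfer} now gives $\tilde R(\hat C)\leq\rho+5\epsilon_1\leq\rho+\epsilon$.
\end{proof}

\subsection{Proof of the lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Part 1: the models.} Let $r=\lfloor4\log\{1/(4\epsilon)\}/\log d\rfloor$, and let $m$ be the largest multiple of 4 with $rm^2\leq d$. The range of $\epsilon$ gives $1\leq r\leq4d/\log d$. Hence $m\to\infty$ as $d\to\infty$, uniformly in $\epsilon$. For large $d$,
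\begin{equation}\label{eq:rm}
m^{-r/2}\geq d^{-r/4}\geq4\epsilon\qquad\text{and}\qquad rm\geq\frac{(dr)^{1/2}}{2}\geq\frac12\Bigl\{\frac{d\log(1/\epsilon)}{\log d}\Bigr\}^{1/2}.
\end{equation}
Let $U_{la}$, for $l\in[r]$ and $a\in[m]$, be independent and uniform on $\{0,1\}$. Let $X$ list all products $U_{la}U_{lb}$, padded with zeros to length $d$. The models are indexed by $J=(J_1,\ldots,J_r)$, where each $J_l\subseteq[m]$ has $m/2$ elements. Put
\[
S_l^J=\sum_{a\in J_l}U_{la}-\frac m4,\qquad Y=\one\Bigl\{\sum_{l=1}^r(S_l^J)^2\leq\frac12\Bigr\}.
\]
Since $U_{la}^2=U_{la}$, the sum of squares is an affine function of $X$. Thus $Y$ is the indicator of a halfspace, and $Y=1$ if and only if every $S_l^J$ is zero. In every model,
\[
\pi_*:=\PP(Y=1)=\biggl\{\binom{m/2}{m/4}2^{-m/2}\biggr\}^r\geq m^{-r/2}\geq4\epsilon .
\]

Let $\Omega$ be uniform on $[-\pi,-\rho]\cup[\rho,\pi]$, and let $\psi(j)=\EE e^{\mathrm{i}\Omega j}$ for $j\in\mathbb{Z}$. Then $\psi$ is real, $\psi(0)=1$, and for $j\neq0$,
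\[
|\psi(j)|=\frac{|\sin(\rho j)|}{(\pi-\rho)|j|}\leq\frac\rho2 .
\]
Define
\[
\Psi_J(X)=\prod_{l=1}^r\psi(S_l^J),\qquad\tilde\eta_J(X)=\frac\rho2+(1-\rho)\Psi_J(X).
\]
If $Y=1$ then $\tilde\eta_J(X)=1-\rho/2$, and if $Y=0$ then $\tilde\eta_J(X)\in[0,\rho]$. Hence $\tilde\eta_J$ defines a Massart model with $\rho$-bounded noise. Its Bayes risk is zero.

\emph{Part 2: correlations.} Let $\Omega'$ be an independent copy of $\Omega$. Conditional on $\Omega$ and $\Omega'$, the expectation of $\exp(\mathrm{i}\Omega S_l^J+\mathrm{i}\Omega'S_l^{J'})$ factorizes over the bits. Each $a\in J_l\setminus J_l'$ contributes a factor of modulus $|\cos(\Omega/2)|\leq e^{-\rho^2/8}$, and the other factors have modulus at most 1. The blocks are independent, so
\[
|\EE(\Psi_J\Psi_{J'})|\leq\exp\Bigl(-\frac{\rho^2}{8}\sum_{l=1}^r|J_l\setminus J_l'|\Bigr).
\]
Now let $J$ and $J'$ be independent and uniform. Each $|J_l\setminus J_l'|$ is hypergeometric, so its moment generating function is at most that of the $\mathrm{Bin}(m/2,1/2)$ distribution \citep[Theorem~4]{Hoeffding}. Since $(1+e^{-t})/2\leq e^{-t/4}$ for $t\in[0,1]$,
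\[
\EE_{J,J'}\bigl[\{\EE(\Psi_J\Psi_{J'})\}^2\bigr]\leq\Bigl(\frac{1+e^{-\rho^2/4}}{2}\Bigr)^{rm/2}\leq\Delta^2,\qquad\text{where }\Delta=e^{-\rho^2rm/64}.
\]
Let $X'$ be an independent copy of $X$. For any fixed function $g$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:second}
\EE_J\bigl[\{\EE(g\Psi_J)\}^2\bigr]=\EE\bigl[g(X)g(X')\,\EE_J\{\Psi_J(X)\Psi_J(X')\}\bigr]\leq\Delta\,\EE(g^2).
\end{equation}

\emph{Part 3: queries.} By~\eqref{eq:rm}, we can choose $c_5$ so that $Q\leq\Delta^{-1/4}$. Fix the internal randomness of the algorithm. Answer each query exactly for the reference model in which $\tilde Y$ is independent of $X$ with mean $\rho/2$. This determines at most $Q$ queries and an output $C$, none of which depends on $J$.

For a query $\phi$, the expectations under model $J$ and under the reference model differ by $(1-\rho)\EE(g\Psi_J)$, where $g=\phi(\cdot,1)-\phi(\cdot,0)$ satisfies $|g|\leq2$. By~\eqref{eq:second}, Markov's inequality and a union bound, all the answers are valid for model $J$, except for a proportion of $J$ that is at most $4Q^3\Delta\leq4\Delta^{1/4}$. For those $J$, we use any valid answers instead.

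Since $|\Psi_J|\leq1$ and $\EE(Y\Psi_J)=\pi_*$, in model $J$ we have $\EE(C\Psi_J)\geq\pi_*-R(C)$. By~\eqref{eq:second} again, the proportion of $J$ with $R(C)\leq\pi_*/2$ is at most $4\Delta/\pi_*^2\leq4\Delta m^r$. Because $m\to\infty$, both $4\Delta^{1/4}$ and $4\Delta m^r$ are at most $1/8$ when $d\geq d_0(\rho)$.

Thus, for at least three quarters of the models, the algorithm receives valid answers and returns a classifier with risk above $\pi_*/2\geq2\epsilon$. Averaging over the internal randomness, there is a model in which its excess risk is at least $3\epsilon/2$.
\end{proof}

\end{document}
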